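\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage[in]{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\RZ}{\mathcal{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\hY}{\widehat{Y}}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\sd}{\operatorname{sd}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{propos}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{quest}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[Fibred manifolds with hyperbolic fundamental groups]{Closed aspherical manifolds with hyperbolic fundamental groups that fibre over the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

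\begin{abstract}
In every odd dimension $n\ge 3$ we construct a closed Riemannian manifold of non-positive sectional curvature that fibres over the circle and has word hyperbolic fundamental group. For $n\ge 5$, the fibre is a closed aspherical manifold whose fundamental group is not hyperbolic and has no Baumslag--Solitar subgroups. The manifolds are iterated branched coverings of the torus, and no arithmetic lattices are used. In even dimensions, the same construction gives cubulated hyperbolic groups with subgroups of type~$F_{k-1}$ but not~$F_k$, for every~$k$. The main tool is a way to choose sparse random branch loci in complexes modelled on right-angular Coxeter groups.
\end{abstract}

\maketitle

\section{Introduction}\label{section_intro}

Our manifolds are connected and oriented. A group is called \textit{hyperbolic\/} if it is word hyperbolic, and a manifold is called \textit{hyperbolic\/} if it has a complete metric of constant curvature~$-1$.

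We say that a manifold \textit{fibres\/} if it is the total space of a smooth locally trivial bundle over the circle. J{\o}rgensen~\cite{Jor77} discovered closed hyperbolic $3$-manifolds that fibre, and Agol~\cite{Ago13} proved that every closed hyperbolic $3$-manifold has a finite-sheeted covering that fibres. For closed manifolds of higher dimension, it has not been clear whether fibring is compatible with negative curvature even in the coarse sense. This paper is devoted to the following question.

\begin{quest}\label{quest_main}
Is there a closed aspherical manifold of dimension $n>3$ that fibres and has hyperbolic fundamental group?
\end{quest}

The question can be traced to Gromov~\cite[\S4.4]{Gro87}, who proposed branched coverings of the $5$-torus as a source of non-hyperbolic subgroups in hyperbolic groups. Bestvina showed that the proposed coverings do not have hyperbolic fundamental groups, see~\cite{Bra99}. Brady~\cite{Bra99} made the method work for products of three graphs. Kropholler~\cite{Kro21} proved that Brady's coverings, which are branched over a locally convex locus, fail for products of more than three graphs.

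The closest result known to us is due to Italiano, Martelli, and Migliorini~\cite{IMM23}, who found hyperbolic $5$-manifolds of finite volume that fibre. These manifolds have cusps, and the hyperbolic groups obtained from them by filling are fundamental groups of singular spaces. For recent work in dimension~$7$, see~\cite{Guo26}. In the opposite direction, Avramidi, Okun, and Schreve~\cite{AOS24} constructed closed aspherical manifolds of odd dimension with hyperbolic fundamental groups such that none of their finite-sheeted coverings fibres. We answer Question~\ref{quest_main} affirmatively in all odd dimensions.

\begin{theorem}\label{theorem_odd}
For every odd $n\ge 3$, there exists a closed smooth manifold~$M^n$ that fibres over the circle, has hyperbolic fundamental group, and carries a Riemannian metric of non-positive sectional curvature. In particular, $M^n$ is aspherical.
\end{theorem}

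Another question of Gromov asks whether a group with a finite classifying space and without Baumslag--Solitar subgroups must be hyperbolic, see~\cite[\S8]{KeLe07}. A counterexample was given in~\cite{IMM23}. The fibres in Theorem~\ref{theorem_odd} show that the answer is negative for closed manifolds as well.

\begin{cor}\label{cor_fibre}
For every even $m\ge 4$, there exists a closed aspherical smooth $m$-manifold whose fundamental group is a non-hyperbolic subgroup of a hyperbolic group. This group contains no Baumslag--Solitar subgroups.
\end{cor}

Recall that a group is of \textit{type\/}~$F_k$ if it has a classifying space with finite $k$-skeleton. In even dimensions our construction gives the following.

\begin{theorem}\label{theorem_even}
For every $n=2k\ge 2$, there exist a closed Riemannian manifold~$M^n$ of non-positive sectional curvature with hyperbolic fundamental group and a Morse function $f:M^n\to S^1$ all of whose critical points have index~$k$. The kernel of $f_*:\pi_1(M^n)\to\Z$ is of type~$F_{k-1}$ and not of type~$F_k$.
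\end{theorem}

The manifolds in both theorems are homeomorphic to non-positively curved cube complexes, and their fundamental groups embed in right-angular Coxeter groups. Subgroups of hyperbolic groups of type~$F_{k-1}$ but not~$F_k$ were found for $k=3$ in~\cite{Bra99}, for $k=4$ in~\cite{LMP24}, and for all~$k$ by Llosa Isenrich and Py~\cite{LlPy24}, who used complex hyperbolic lattices. As far as we know, cubulated examples were available for small~$k$ only. Further, the closed aspherical manifolds of large dimension with hyperbolic fundamental groups that we know from the literature are all made from arithmetic locally symmetric spaces, see~\cite{GrTh87}, \cite{ChDa95}, \cite{Ont20}. The non-arithmetic construction of Januszkiewicz and \'Swi\k{a}tkowski~\cite{JaSw03} gives pseudo-manifolds. Our construction starts from a flat torus.

The approach has features in common with Gaifullin's work on realisation of cycles~\cite{Gai13}. His idea is that a manifold glued by means of a right-angular Coxeter group becomes very flexible after passing to a subgroup of finite index. Different mirrors then become independent generators, which can be given new labels. In his main construction the required finite-sheeted covering is defined by a mapping~$\theta$ from the set of chambers to a free product~$\F$ of groups of order~$2$, together with a subgroup of finite index in~$\F$. We use a random mapping~$\theta$ to such a free product to select branch loci. The fundamental groups of the aspherical small covers used in~\cite{Gai13} are never hyperbolic for $n\ge 5$, see~\cite{JaSw03}, and branching removes this restriction. Killing flats by branching is the idea of Gromov and Brady. Our framework is that of Haglund and Wise~\cite{HaWi08}. Alternating between finite coverings and new Coxeter groups also appears in Osajda's construction~\cite{Osa13}.

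The difficulty is that branching creates flats as well as destroying them: a flat strip between two components of the branch locus can be unfolded to a plane. We therefore branch over a family so sparse that, on a prescribed scale, every new flat consists of boundedly many pieces of old ones. A random sparse family still meets every large flat rectangle of a prescribed type. The reason is that the probability of missing a rectangle decays exponentially in its area, while the number of rectangles grows only exponentially in the perimeter.

Section~\ref{section_cubes} describes the cube complexes that we use and three operations on them. In section~\ref{section_main} we state a general theorem on hyperbolic branched coverings and reduce it to one inductive step. Section~\ref{section_random} contains the choice of the branch locus, and the inductive step is proved in section~\ref{section_step}. In section~\ref{section_torus} we apply the general theorem to the torus and prove the results stated above.

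\section{Complexes glued of cubes}\label{section_cubes}

We put $[n]=\{1,\ldots,n\}$. For $\CAT(0)$ cube complexes we refer to~\cite{BrHa99}, \cite{Sag95}, and~\cite{HaWi08}. Distances, balls, and geodesics in such a complex are taken in its $1$-skeleton. Every hyperplane is convex and divides the complex into two parts. The largest subcomplexes contained in these parts are convex, and are called \textit{half-spaces\/}. An edge path is a geodesic if and only if it crosses no hyperplane twice. We say that a hyperplane \textit{meets\/} a ball if it is dual to an edge with both ends in this ball.

Let $K$ be a finite flag simplicial complex with vertex set~$S$. The right-angular Coxeter group~$W_K$ is generated by the involutions $s\in S$, two of which commute if they are joined by an edge. Let $\RZ_K\subset[-1,1]^S$ consist of all points~$x$ such that the set $\{s:|x_s|<1\}$ is empty or spans a simplex of~$K$. If $K$ is dual to a simple polytope~$P$, then $\RZ_K$ is the manifold~$\RZ_P$ of~\cite{Gai13} with its decomposition into cubes. The universal covering~$\U_K$ of~$\RZ_K$ is a $\CAT(0)$ cube complex with vertex set~$W_K$ and edges $\{g,gs\}$. The hyperplane dual to $\{g,gs\}$ is the mirror of the reflection~$gsg^{-1}$, and distinct hyperplanes correspond to distinct reflections, see~\cite{Dav08}.

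Suppose that the vertices of~$K$ are coloured by elements of~$[n]$ so that adjacent vertices have different colours. A \textit{marking\/} of a finite connected cube complex~$X$ is a labelling of its edges by vertices of such a complex~$K$ with the following properties:
\begin{itemize}
\item[(M1)] opposite edges of every square have the same label;
\item[(M2)] the labelling maps the link of every vertex of~$X$ isomorphically onto a full subcomplex of~$K$.
\end{itemize}
For example, $\RZ_K$ is marked. Edges and hyperplanes of a marked complex inherit colours from their labels, and distinct hyperplanes of the same colour are disjoint.

Let $X$ be marked and let $G=\pi_1(X)$. By~(M2), all links are flag complexes, so the universal covering~$\tX$ is $\CAT(0)$. Reading the labels along edge paths gives a homomorphism $G\to W_K$ and an equivariant local isometry $\tX\to\U_K$. The latter is an embedding onto a convex subcomplex. Hence $G\subset W_K$, and every hyperplane~$V$ of~$\tX$ determines a reflection $t_V\in W_K$. The correspondence $V\mapsto t_V$ is injective, and $t_{gV}=gt_Vg^{-1}$.

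\begin{propos}\label{propos_separation}
For a marked complex~$X$, there is a constant~$C$ such that the following holds for every integer $r\ge 1$.
\begin{itemize}
\item[(a)] $W_K$ has a normal subgroup~$N_r$ of index at most~$C^r$ that contains no non-trivial elements of length at most~$r$.
\item[(b)] $G$ has a subgroup~$G_r$ of index at most~$C^r$ such that distinct hyperplanes of~$\tX$ meeting one ball of radius~$r$ lie in distinct $G_r$-orbits.
\end{itemize}
\end{propos}

\begin{proof}
The Tits representation of~$W_K$ on~$\Z^S$ is faithful. A generator~$s$ takes the basis vector~$e_s$ to~$-e_s$, and takes any other~$e_t$ either to~$e_t$ or to $e_t+2e_s$. So the matrix entries of an element of length at most~$r$ do not exceed~$3^r$ in absolute value. Take for~$N_r$ the kernel of the reduction modulo $3^r+2$.

Put $G_r=G\cap N_{4r+2}$. If $V\ne V'$ meet one ball of radius~$r$, then $t_Vt_{V'}$ is conjugate to a non-trivial element of length at most $4r+2$. If $V'=gV$ with $g\in G_r$, then $t_Vt_{V'}=(t_Vgt_V)g^{-1}\in N_{4r+2}$. These two assertions are incompatible.
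\end{proof}

We say that a marked complex \textit{has coordinates\/} if $G$ lies in the kernel of the homomorphism $W_K\to\Z_2^S$. Then $X$ maps to~$\RZ_K$, and we obtain functions $x_s:X\to[-1,1]$. On a cube with an edge labelled by~$s$, the function~$x_s$ is the linear coordinate along this edge. On any other cube it is a constant~$\pm1$. We shall use three operations.

1. \textit{Refinement.} Let $G'\subset G$ be a subgroup of finite index and let $S'$ be the set of $G'$-orbits of hyperplanes of~$\tX$. Join two elements of~$S'$ if their labels are adjacent in~$K$, and take the flag complex on this graph. Labelling every edge by the orbit of the dual hyperplane, we obtain a marking of~$\tX/G'$ with the same colours. The finite-sheeted covering corresponding to the kernel of $G'\to\Z_2^{S'}$ has coordinates. We call it the \textit{refinement\/} of~$X$ associated with~$G'$.

2. \textit{Subdivision.} Cutting every $k$-cube of~$X$ into $2^k$ cubes gives a cube complex~$\sd X$ with coloured edges. Every hyperplane~$V$ of~$\tX$ becomes a subcomplex of~$\sd\tX$ lying between two parallel hyperplanes of~$\sd\tX$. We denote them by $V^+$ and~$V^-$, in an arbitrary order.

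3. \textit{Branching.} Suppose that $X$ has coordinates. Let $a\ne b$ be colours, and let $E$ be a set of edges $e=\{s,t\}$ of~$K$, with $s$ of colour~$a$ and $t$ of colour~$b$. Put $z_e=x_s+ix_t$ and
$$
X(E)=\bigl\{(y,\zeta)\in X\times\C^E:\ \zeta_e^2=z_e(y)\text{ for all }e\in E\bigr\}.
$$
The projection $X(E)\to X$ is a finite-sheeted covering outside the \textit{branch locus\/}, which is the union of the sets $\{z_e=0\}$. A cube has at most one direction of each colour, so at most one function~$z_e$ vanishes at any point. On a cube of~$\sd X$, every~$z_e$ takes values in a closed quadrant and thus has a continuous square root. Therefore the cubes of~$\sd X$ lift to~$X(E)$ and make it a cube complex.

\begin{propos}\label{propos_marking}
Every connected component~$X'$ of~$X(E)$ has a marking such that the projection $X'\to\sd X$ preserves colours. If $X$ is a closed oriented PL manifold, then so is~$X'$, and the projection has non-zero degree.
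\end{propos}

\begin{proof}
A new label is a triple $(s,\sigma,\beta)$. Here $s\in S$, $\sigma=\pm1$, and $\beta$ assigns to every $e\in E$ containing~$s$ a continuous branch of~$\sqrt{z_e}$ on the half-plane $\sigma x_s>0$ of the $z_e$-plane. The colour of this label is the colour of~$s$. Join $(s,\sigma,\beta)$ to $(t,\tau,\gamma)$ if $s$ and~$t$ are adjacent in~$K$ and, in the case $e=\{s,t\}\in E$, the two branches of~$\sqrt{z_e}$ agree on the common quadrant. Let $K'$ be the flag complex on this graph.

An edge of~$X'$ is parallel to a direction~$s$, and $x_s$ has a constant sign~$\sigma$ on its interior. The functions~$\zeta_e$ determine the branches~$\beta$. This labelling satisfies~(M1), and two edges that span a square have adjacent labels.

Let $v$ be a vertex of~$X'$ lying over the centre~$y$ of a cube of~$X$, and let $T\subset S$ be the set of directions of this cube. By~(M2) for~$X$, the link of~$y$ in~$\sd X$ is the join of the $0$-spheres $\{(s,1),(s,-1)\}$, $s\in T$, with a full subcomplex of the link of~$T$ in~$K$. It is a flag complex. Its vertices have distinct pairs $(s,\sigma)$, and two of them are adjacent exactly when their directions are adjacent in~$K$.

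If no function~$z_e$ vanishes at~$y$, then $v$ has the same link, and (M2) follows. If $z_e(y)=0$, then $e\subset T$, and the two directions in~$e$ give a join factor that is a circuit of length~$4$. The link of~$v$ is obtained by replacing this factor with its connected double covering. The eight vertices of the new circuit have distinct labels, and two of these labels are adjacent in~$K'$ exactly when the vertices are consecutive. So (M2) holds in this case too.

In both cases the links of $v$ and~$y$ are PL homeomorphic. The branch locus has codimension~$2$, so an orientation of~$X$ lifts to~$X'$. This proves the last assertion.
\end{proof}

An \textit{elementary branched covering of type\/}~$\{a,b\}$ is a composite $X'\to X_1\to X$, where $X_1$ is a refinement of~$X$ and $X'$ is a component of~$X_1(E)$ for a set~$E$ of edges with colours $a$ and~$b$.

\section{Hyperbolic branched coverings}\label{section_main}

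All results of the introduction will be deduced from the following theorem.

\begin{theorem}\label{theorem_tower}
Let $X_0$ be a marked complex with $n\ge 2$ colours, and let $q=\binom n2$. Then there is a tower
$$
X_q\to X_{q-1}\to\cdots\to X_0
$$
of elementary branched coverings, one of each type, such that $\pi_1(X_q)$ is hyperbolic.
\end{theorem}

To prove it we need to measure the flats of each type. A \textit{rectangle\/} in a $\CAT(0)$ cube complex is a mapping of the standard grid $[0,k]\times[0,l]$, $k,l\ge0$, that takes every cell isomorphically onto a cell, and takes the bottom side and the left side to geodesics $\alpha$ and~$\beta$. Its \textit{size\/} is $\max(k,l)$. Parallel lines of the grid cross the same sequence of hyperplanes, so the restriction of a rectangle to a subgrid is again a rectangle.

We use the following criterion, see~\cite{Hag14} and~\cite[Theorem~3.1]{Gen19}. The $1$-skeleton of a $\CAT(0)$ cube complex is hyperbolic if, for some~$r$, the grid $[0,r]^2$ has no cubical embedding in it that is isometric on $1$-skeleta. Any such embedding is a rectangle in our sense.

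Let $X$ be a marked complex or the subdivision of one. Denote by~$\ell_a(\alpha)$ the number of edges of colour~$a$ in a path~$\alpha$. For $a\ne b$, put
$$
\Phi_{ab}(X,r)=\max\,\ell_a(\alpha)\ell_b(\beta),\qquad
\kappa_{ab}(X)=\inf_{r\ge1}\frac{\Phi_{ab}(X,r)}{r^2},
$$
where the maximum is taken over all rectangles of size at most~$r$ in~$\tX$. Clearly, $\kappa_{ab}=\kappa_{ba}$. The product $\ell_a(\alpha)\ell_b(\beta)$ counts the squares of the grid that have horizontal colour~$a$ and vertical colour~$b$. Cutting a grid into subgrids, we get $\Phi_{ab}(X,R)\le\lceil R/r\rceil^2\Phi_{ab}(X,r)$. Hence the infimum is also the limit as $r\to\infty$.

\begin{propos}\label{propos_criterion}
If $\sum_{a\ne b}\kappa_{ab}(X)<1$, where the sum is over ordered pairs, then $\pi_1(X)$ is hyperbolic.
\end{propos}

\begin{proof}
For large~$r$, we have $\sum_{a\ne b}\Phi_{ab}(X,r)<r^2$. The two directions of a square have different colours. So $\tX$ contains no rectangle with $k=l=r$, and the above criterion applies.
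\end{proof}

Thus we do not have to remove all flats of a given type in one step. It is enough to make the number~$\kappa_{ab}$ small and to keep it small. This is the inductive step.

\begin{propos}\label{propos_step}
Let $X$ be a marked complex, let $a\ne b$ be colours, and let $0<\varepsilon<1$. Then there is an elementary branched covering $X'\to X$ of type~$\{a,b\}$ such that
$$
\kappa_{ab}(X')\le\varepsilon,\qquad
\kappa_{cd}(X')\le A\,\kappa_{cd}(X)+\varepsilon\quad\text{for all }c\ne d,
$$
where $A=4\cdot17^2$.
\end{propos}

\begin{proof}[Proof of Theorem~\ref{theorem_tower}]
Choose $\varepsilon$ so that $n^2A^q\varepsilon<1$, and apply Proposition~\ref{propos_step} to all pairs of colours in turn. At the end, every number $\kappa_{ab}(X_q)$ is at most $(1+A+\cdots+A^{q-1})\varepsilon\le A^q\varepsilon$. It remains to use Proposition~\ref{propos_criterion}.
\end{proof}

\begin{remark}
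Let $K$ be the barycentric subdivision of the boundary of the $n$-simplex, coloured by dimension. Gaifullin~\cite{Gai13} proved that a multiple of any $n$-dimensional integral homology class of any space is the image of the fundamental class of a finite-sheeted covering of~$\RZ_K$. This property passes to every manifold that maps to~$\RZ_K$ with non-zero degree. Taking $X_0=\RZ_K$, we see that in every dimension such a universal manifold can be chosen to be a non-positively curved cube complex with hyperbolic fundamental group.
\end{remark}

\section{A probabilistic construction}\label{section_random}

In this section we fix a marked complex~$X$, a number $0<\delta<1$, and an integer $\rho\ge1$. The subgroups~$G_r$ are those of Proposition~\ref{propos_separation}.

We would like to select pairs of hyperplanes at random and then discard those that come close to each other. This cannot be done directly, since a hyperplane may come close to infinitely many others. So we first map the hyperplanes to a set in which every element has boundedly many neighbours. By a \textit{neighbour relation\/} we mean any reflexive symmetric relation.

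\begin{propos}\label{propos_theta}
For every colour~$a$, there are constants $\Delta$ and~$C'$ with the following property. For every $r\ge1$, there exist a finite set~$\Omega$ with a neighbour relation in which each element has at most~$\Delta$ neighbours, a subgroup $G'\subset G_\rho$ of index at most~$(C')^r$ in~$G$, and a $G'$-invariant mapping~$\varphi$ from the set of hyperplanes of colour~$a$ in~$\tX$ to~$\Omega$ such that
\begin{itemize}
\item[(a)] distinct hyperplanes meeting one ball of radius~$\rho$ are mapped to distinct neighbours;
\item[(b)] if a geodesic of length at most~$r$ crosses $\ell\ge\delta r$ hyperplanes of colour~$a$, then $\varphi$ takes at least~$\ell/2$ different values on them.
\end{itemize}
\end{propos}

\begin{proof}
The number of $G_r$-orbits of edge paths of length at most~$r$ does not exceed~$C_1^r$, where $C_1\ge1$ depends only on~$X$. Choose~$D$ so that $C_1(2D^{-1/4})^{\delta}<1$. Let $\F$ be the free product of $D$ groups of order~$2$, and let $T$ be its Cayley tree.

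To every $G_r$-orbit of hyperplanes of colour~$a$ assign one of the $D$ generators of~$\F$, uniformly and independently. Every edge path then spells a word, with one letter for each edge of colour~$a$. The boundary of a square spells either the empty word or the square of a generator. Hence, starting from a base vertex, we obtain a mapping~$\theta$ from the vertex set of~$\tX$ to~$\F$. It does not increase distances, and it is equivariant with respect to a homomorphism $\theta_*:G_r\to\F$. Hyperplanes of colour~$a$ do not cross each other. So $\theta$ takes all edges dual to such a hyperplane~$V$ to a single edge~$\theta(V)$ of~$T$.

Consider a geodesic as in~(b). By Proposition~\ref{propos_separation}(b), its $\ell$ letters are independent. Given the previous letters, each letter cancels with probability at most~$1/D$. If the reduced word is shorter than~$\ell/2$, then more than~$\ell/4$ letters cancel. The probability of this event is at most
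$$
2^{\ell}D^{-\ell/4}\le(2D^{-1/4})^{\delta r}<C_1^{-r}.
$$
Therefore we can fix an assignment for which the reduced word of every such geodesic has length at least~$\ell/2$.

The group~$\F$ is a right-angular Coxeter group. Let $N\subset\F$ be the subgroup given for it by Proposition~\ref{propos_separation}(a). Since $N$ is normal, its non-trivial elements move every vertex of~$T$ by more than~$r$. So the edges of a geodesic of length at most~$r$ in~$T$ lie in distinct $N$-orbits.

Let $\Omega$ be the set of pairs consisting of an $N$-orbit of edges of~$T$ and a $G_\rho$-orbit of hyperplanes of~$\tX$. Two pairs are neighbours if their first components contain edges at distance at most~$2\rho$. The number of neighbours is bounded in terms of $D$, $\rho$, and~$X$. Put
$$
\varphi(V)=\bigl(N\theta(V),\,G_\rho V\bigr),\qquad G'=G_\rho\cap\theta_*^{-1}(N).
$$
The index of~$G'$ is at most $|G:G_\rho|\,|G:G_r|\,|\F:N|$, which is bounded by an exponential function of~$r$. Property~(a) follows from the choice of~$G_\rho$, and property~(b) from the choice of $\theta$ and~$N$.
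\end{proof}

A hyperplane crossed by a geodesic is called \textit{inner\/} for this geodesic if it is neither the first nor the last hyperplane of its colour that the geodesic crosses.

\begin{propos}\label{propos_selection}
Let $a\ne b$ be colours. For every sufficiently large~$r$, there exist a subgroup $G'\subset G_\rho$ of finite index and a set~$\E$ of pairs $(V,H)$ of hyperplanes of~$\tX$, of colours $a$ and~$b$ respectively, such that
\begin{itemize}
\item[(a)] whether $(V,H)$ belongs to~$\E$ depends only on the orbits $G'V$ and~$G'H$;
\item[(b)] for every ball of radius~$\rho$, at most one pair in~$\E$ has both hyperplanes meeting this ball;
\item[(c)] if geodesics $\alpha$ and~$\beta$ of length at most~$r$ start at the same vertex, $\ell_a(\alpha)\ge\delta r$, and $\ell_b(\beta)\ge\delta r$, then there is a pair $(V,H)\in\E$ with $V$ inner for~$\alpha$ and $H$ inner for~$\beta$.
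\end{itemize}
\end{propos}

\begin{proof}
Apply Proposition~\ref{propos_theta} to both colours, with a common constant~$\Delta$. We get mappings $\varphi_a$ and~$\varphi_b$ to sets $\Omega_a$ and~$\Omega_b$. Let $G'$ be the intersection of the two subgroups. Two elements of $\Omega_a\times\Omega_b$ are called neighbours if they are neighbours in both coordinates. Each element has at most~$\Delta^2$ neighbours, including itself.

Toss an independent fair coin for every element of $\Omega_a\times\Omega_b$. An element is \textit{selected\/} if its coin shows heads and the coins of all its other neighbours show tails. Let $\E$ consist of all pairs $(V,H)$ such that $(\varphi_a(V),\varphi_b(H))$ is selected. Property~(a) is clear. Two distinct neighbours are never both selected, so (b) follows from Proposition~\ref{propos_theta}(a).

Let $\alpha$ and~$\beta$ be as in~(c). By Proposition~\ref{propos_theta}(b), for large~$r$ the pairs of inner hyperplanes give at least $(\delta r/2-2)^2$ elements of $\Omega_a\times\Omega_b$. Choosing greedily, we find among them at least $(\delta r/2-2)^2/\Delta^4$ elements with pairwise disjoint sets of neighbours. These elements are selected independently, each with probability at least~$2^{-\Delta^2}$. So (c) fails for $\alpha$ and~$\beta$ with probability at most~$e^{-cr^2}$, where $c>0$ does not depend on~$r$.

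The number of $G'$-orbits of pairs $(\alpha,\beta)$ is at most~$C_2^r$, where $C_2$ does not depend on~$r$ either. For large~$r$ we have $C_2^re^{-cr^2}<1$, and then some outcome satisfies~(c).
\end{proof}

\section{Proof of Proposition~\ref{propos_step}}\label{section_step}

First we compare $X$ with its subdivision. Let $\nu:\sd\tX\to\tX$ be the mapping that, in every cube and for every hyperplane~$V$, contracts the edges dual to~$V^-$ and stretches the edges dual to~$V^+$ to edges dual to~$V$. After deleting the contracted edges, $\nu$ takes geodesics to geodesics and rectangles to rectangles, without increasing lengths.

Suppose that a geodesic~$\alpha$ in~$\sd\tX$ crosses exactly one of the hyperplanes $V^+$ and~$V^-$. Then an endpoint of~$\alpha$ lies on~$V$, and so does the whole part of~$\alpha$ between this endpoint and the crossing edge. This part has no edges of the colour of~$V$. Hence there are at most two such hyperplanes~$V$ of each colour, and we obtain
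\begin{equation}\label{eq_collapse}
\ell_c(\alpha)\le 2\ell_c(\nu\alpha)+2\qquad\text{for every colour }c.
\end{equation}
We also see that
\begin{itemize}
\item[$(*)$] \textit{if $V$ is inner for~$\nu\alpha$, then $\alpha$ crosses both $V^+$ and~$V^-$.}
\end{itemize}

By~\eqref{eq_collapse}, we have $\Phi_{cd}(\sd X,r)\le4\Phi_{cd}(X,r)+8r+4$. So we can choose~$r_0$ such that
\begin{equation}\label{eq_r0}
\Phi_{cd}(\sd X,r_0)\le\Bigl(4\kappa_{cd}(X)+\frac{\varepsilon}{17^2}\Bigr)r_0^2
\qquad\text{for all }c\ne d.
\end{equation}
Put $\rho=r_0+n$ and $\delta=\varepsilon/4$. Take $r\ge4/\varepsilon$, $G'$, and~$\E$ from Proposition~\ref{propos_selection}.

Replace~$X$ by its refinement associated with~$G'$. This does not change~$\tX$ or the colours. Now distinct hyperplanes meeting one ball of radius~$\rho$ have distinct labels, and membership in~$\E$ is determined by labels. Let $E$ be the set of those edges of the new complex~$K$ whose ends are the labels of a pair in~$\E$, and let $X'$ be a component of~$X(E)$.

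Let $p:\tX'\to\sd\tX$ be a lift of the projection. We keep the notation $x_s$, $z_e$, and~$\zeta_e$ for the lifted functions. The mapping $(p,\zeta)$ is a covering of~$\tX'$ over a component of the space
$$
\tX(E)=\bigl\{(y,\zeta)\in\tX\times\C^E:\ \zeta_e^2=z_e(y)\text{ for all }e\in E\bigr\}.
$$
In particular, $p$ is a covering outside the branch locus. We study $p$ first on the scale~$r_0$ and then on the scale~$r$.

\begin{propos}\label{propos_short}
If $\alpha'$ is a geodesic of length at most~$r_0$ in~$\tX'$, then $\alpha=p\alpha'$ is a concatenation of at most $17$ geodesics of~$\sd\tX$.
\end{propos}

\begin{proof}
The initial point of~$\alpha$ lies on at most $n$ hyperplanes of~$\tX$, and each edge of~$\alpha$ reaches at most one more. Let $Y$ be the intersection of all half-spaces of~$\tX$ that contain~$\alpha$. This convex subcomplex is crossed only by hyperplanes that intersect~$\alpha$. So its diameter is at most~$\rho$, and the hyperplanes crossing it have distinct labels.

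By Proposition~\ref{propos_selection}(b), at most one of the functions~$z_e$ has a zero in~$Y$. Since $Y$ is simply connected, each of the others has a continuous square root on~$Y$ that agrees with~$\zeta_e$ along~$\alpha'$. If no~$z_e$ has a zero, then $\sd Y$ lifts to~$\tX'$ together with~$\alpha$. A shorter path in~$\sd Y$ with the same endpoints would lift as well, so $\alpha$ is a geodesic.

Now suppose that $z_e$ has a zero in~$Y$, where $e=\{s,t\}$. Let $V$ and~$H$ be the hyperplanes crossing~$Y$ with labels $s$ and~$t$. Using the chosen square roots, we regard
$$
\hY=\{(y,\zeta)\in Y\times\C:\ \zeta^2=z_e(y)\}
$$
as a subcomplex of~$\tX(E)$. Cover~$\hY$ by the preimages of the eight closed sectors $j\pi/4\le\arg\zeta\le(j+1)\pi/4$. The intersection of any family of these subcomplexes projects isomorphically onto one of the following subsets of~$Y$: a closed quarter cut out by $V$ and~$H$, a closed half of $V\cap Y$ or of~$H\cap Y$, or $V\cap H\cap Y$. All these sets are non-empty and convex. By the nerve theorem, $\hY$ is contractible. Hence $\hY$ lifts to a subcomplex of~$\tX'$ containing~$\alpha'$.

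The four sets $V^{\pm}\cap Y$ and $H^{\pm}\cap Y$ are convex, and each has two lifts to~$\hY$. So the edges of~$\hY$ on which $\zeta$ is not constant are dual to at most eight hyperplanes of~$\tX'$. The geodesic~$\alpha'$ therefore contains at most eight such edges. They divide the rest of~$\alpha'$ into at most nine subpaths, each lying in a level set of~$\zeta$. Such a level set projects isomorphically onto a convex subcomplex of~$\sd Y$. As before, it follows that each subpath projects to a geodesic.
\end{proof}

\begin{propos}\label{propos_long}
Let $\alpha'$ and~$\beta'$ be the sides of a rectangle~$R'$ of size at most~$r$ in~$\tX'$. Then $\ell_a(\alpha')<2\delta r+2$ or $\ell_b(\beta')<2\delta r+2$.
\end{propos}

\begin{proof}
Assume the contrary, and put $\alpha=p\alpha'$, $\beta=p\beta'$. Let us show that $\alpha$ is a geodesic. Take a row of squares of~$R'$ whose vertical edges have colour~$b$. Its middle line projects into a hyperplane~$J$ of colour~$b$ in~$\sd\tX$. The branch locus is contained in the union of the hyperplanes of colour~$b$ of the unsubdivided complex~$\tX$, so it is disjoint from~$J$. Hence the component~$J'$ of~$p^{-1}(J)$ that contains the middle line projects homeomorphically onto~$J$.

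Suppose that two edges of~$\alpha$ are dual to the same hyperplane~$U$. The centres of the two corresponding squares of the row project to points of the convex set $U\cap J$. Join these points by a path in $U\cap J$ and lift it to~$J'$. The lift joins the two centres inside one component of~$p^{-1}(U)$, that is, inside one hyperplane of~$\tX'$. Then $\alpha'$ crosses this hyperplane twice, which is impossible. So $\alpha$ is a geodesic. The same argument with a column of colour~$a$ shows that $\beta$ is a geodesic.

By~\eqref{eq_collapse}, Proposition~\ref{propos_selection}(c) applies to $\nu\alpha$ and~$\nu\beta$. Together with~$(*)$, it gives a pair $(V,H)\in\E$ such that $\alpha$ crosses both~$V^{\pm}$ and $\beta$ crosses both~$H^{\pm}$. The hyperplanes $V^+$ and~$H^+$ cross in a square of~$pR'$. Hence the labels $s$ and~$t$ of $V$ and~$H$ are adjacent, and $e=\{s,t\}\in E$.

Consider the subgrid whose outer columns correspond to~$V^{\pm}$ and whose outer rows correspond to~$H^{\pm}$. Its vertical edges do not have colour~$a$, and its horizontal edges do not have colour~$b$. So on this subgrid $x_s$ depends only on the horizontal coordinate, and $x_t$ depends only on the vertical one. Each of them changes monotonically from one end of~$[-1,1]$ to the other. Therefore the restriction of $z_e=x_s+ix_t$ to the boundary of the subgrid does not vanish and has winding number~$\pm1$ about~$0$. But it has the continuous square root $\zeta_e\circ R'$, a contradiction.
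\end{proof}

Proposition~\ref{propos_long} gives $\Phi_{ab}(X',r)\le(2\delta r+2)r\le\varepsilon r^2$, so $\kappa_{ab}(X')\le\varepsilon$. By Proposition~\ref{propos_short}, every rectangle of size at most~$r_0$ in~$\tX'$ can be cut into at most $17^2$ parts that project to rectangles in~$\sd\tX$. Using~\eqref{eq_r0}, we obtain
$$
\kappa_{cd}(X')\le\frac{\Phi_{cd}(X',r_0)}{r_0^2}
\le17^2\,\frac{\Phi_{cd}(\sd X,r_0)}{r_0^2}
\le A\,\kappa_{cd}(X)+\varepsilon.
$$
This completes the proof of Proposition~\ref{propos_step}, and hence of Theorem~\ref{theorem_tower}.

\section{Proofs of Theorems~\ref{theorem_odd} and~\ref{theorem_even}}\label{section_torus}

Let $K$ be the join of $n$ copies of the $0$-sphere, the $a$th copy having colour~$a$. Then $X_0=\RZ_K$ is the product of $n$ circuits of length~$4$. We identify it with the torus $T^n=(\R/4\Z)^n$ divided into unit cubes. Take the tower given by Theorem~\ref{theorem_tower} and put $M=X_q$. By Proposition~\ref{propos_marking}, $M$ is a closed oriented manifold, and the projection $M\to T^n$ has non-zero degree. The group~$\pi_1(M)$ is hyperbolic. Since $M$ is marked, this group embeds in a right-angular Coxeter group. We denote by $u_1,\ldots,u_n$ the coordinates on~$T^n$ and their pull-backs to the spaces of the tower.

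\begin{propos}\label{propos_charts}
For every point $y\in M$, there are pairwise disjoint pairs of colours $a_1<b_1$, \dots, $a_m<b_m$, where $m\ge0$, and a chart around~$y$ of the following form. Its coordinates are complex numbers $w_1,\ldots,w_m$ and the functions~$u_c$ for all colours~$c$ outside these pairs, and
\begin{equation}\label{eq_chart}
w_h^2=\bigl(u_{a_h}-u_{a_h}(y)\bigr)+i\bigl(u_{b_h}-u_{b_h}(y)\bigr),\qquad h=1,\ldots,m.
\end{equation}
\end{propos}

\begin{proof}
We prove the assertion for~$X_j$ by induction on~$j$, together with the following addition: the numbers $u_{a_h}(y)$ and~$u_{b_h}(y)$ are multiples of~$2^{-j}$. For $j=0$ there is nothing to prove. Where the projection $X_j\to X_{j-1}$ is a local homeomorphism, we lift the chart.

Let this projection have type~$\{a,b\}$, $a<b$, and let $y$ lie over the branch locus. The cubes of~$X_{j-1}$ project to cubes of side~$2^{1-j}$ in~$T^n$, and the branch locus passes through their centres. So $u_a(y)$ and~$u_b(y)$ are odd multiples of~$2^{-j}$. By the inductive assumption, neither $a$ nor~$b$ belongs to a pair at the image of~$y$ in~$X_{j-1}$. Thus $u_a$ and~$u_b$ are among the coordinates there. The function~$z_e$ that vanishes at this point equals
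$$
\bigl(u_a-u_a(y)\bigr)+i\bigl(u_b-u_b(y)\bigr)
$$
up to a non-zero constant factor and complex conjugation. So we can replace the coordinates $u_a$ and~$u_b$ by a suitable multiple of~$\zeta_e$ or of~$\bar\zeta_e$.
\end{proof}

Near any other point of such a chart, the chart centred at that point is obtained by replacing each non-vanishing~$w_h$ with $u_{a_h}$ and~$u_{b_h}$, and possibly changing the signs of the other~$w_h$. So these charts define a smooth structure on~$M$. Let $Z_{ab}$ be the set of all points at which the pair $a<b$ occurs. It is a compact, possibly disconnected, submanifold of codimension~$2$. The corresponding coordinate~$w$ is defined up to sign in a neighbourhood of~$Z_{ab}$, and vanishes exactly on~$Z_{ab}$.

\begin{propos}\label{propos_metric}
The manifold~$M$ has a Riemannian metric of non-positive sectional curvature in which all intersections of the submanifolds~$Z_{ab}$ are totally geodesic.
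\end{propos}

\begin{proof}
We smooth the cone singularities in the usual way, cf.~\cite{GrTh87}. In a chart from Proposition~\ref{propos_charts}, the pull-back of the flat metric is $\sum_h4|w_h|^2|dw_h|^2+\sum_c du_c^2$. Let $\psi$ be the convolution of $\log(2|w|)$ with a non-negative radial mollifier supported in the disc $|w|<\eta$. Then $\psi$ is smooth, radial, and subharmonic, and it equals $\log(2|w|)$ for $|w|\ge\eta$. The metric $e^{2\psi}|dw|^2$ on~$\C$ has non-positive curvature.

In the tube $|w|<\eta$ around each~$Z_{ab}$, add the tensor $(e^{2\psi}-4|w|^2)|dw|^2$ to the pulled back metric. Cover~$M$ by finitely many relatively compact open subsets of the charts. For small~$\eta$, each of these subsets meets only the tubes corresponding to the pairs of its own chart. The new metric on it is then
$$
\sum_he^{2\psi(w_h)}|dw_h|^2+\sum_c du_c^2 .
$$
This is a Riemannian product of non-positively curved surfaces and a Euclidean space, and both assertions follow.
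\end{proof}

Consider the mapping
$$
f=u_1+\cdots+u_n:\ M\to\R/4\Z.
$$
By~\eqref{eq_chart}, in the chart centred at a point~$y$ we have
\begin{equation}\label{eq_f}
f=\mathrm{const}+\sum_{h=1}^m\operatorname{Re}\bigl((1-i)w_h^2\bigr)+\sum_c u_c,
\end{equation}
where the last sum has $n-2m$ terms.

\begin{proof}[Proof of Theorem~\ref{theorem_odd}]
If $n$ is odd, then the last sum in~\eqref{eq_f} is never empty. So $f$ is a submersion. Since $M$ is closed, $f$ is a smooth locally trivial bundle by Ehresmann's theorem. The remaining properties of~$M$ have been proved above.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_fibre}]
Take $n=m+1$. Lifting~$f$ to a finite-sheeted covering of the circle, we may assume that its fibre~$L$ is connected. Then $L$ is a closed aspherical $m$-manifold, and $\pi_1(M)=\pi_1(L)\rtimes\Z$. Being a subgroup of a hyperbolic group, $\pi_1(L)$ has no Baumslag--Solitar subgroups. The monodromy has infinite order in $\operatorname{Out}(\pi_1(L))$, for otherwise $\pi_1(M)$ would contain~$\Z^2$.

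We finish by a standard argument, cf.~\cite{IMM23}. A hyperbolic group with infinite outer automorphism group splits non-trivially over a virtually cyclic, possibly finite, subgroup~\cite{BeFe95}. Suppose that $\pi_1(L)$ has such a splitting. The edge group is trivial or infinite cyclic, because $\pi_1(L)$ is torsion-free. The vertex groups have infinite index, so they are fundamental groups of non-compact aspherical $m$-manifolds and have zero homology in degree~$m$. Since $m\ge3$, the Mayer--Vietoris sequence gives $H_m(L,\Z)=0$, which is false. Thus $\pi_1(L)$ is not hyperbolic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem_even}]
Let $n=2k$. By~\eqref{eq_f}, the critical points of~$f$ are the points with $m=k$. They are non-degenerate and have index~$k$.

Let us show that such points exist. Take a point with the largest number~$m$ of pairs, and let $Z$ be the component through this point of the intersection of the corresponding $m$ submanifolds~$Z_{ab}$. By maximality, no further pair occurs at any point of~$Z$. So the remaining functions~$u_c$ give a local diffeomorphism of the closed manifold~$Z$ to~$T^{n-2m}$. Hence $Z$ is a torus. It is totally geodesic in a non-positively curved manifold, so $\Z^{n-2m}$ embeds in~$\pi_1(M)$. Hyperbolicity now implies $m=k$.

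The projection $M\to T^n$ has non-zero degree, so $f_*$ is non-trivial. Let $\overline M$ be the infinite cyclic covering corresponding to~$\ker f_*$. It is a classifying space for this group. The mapping~$f$ lifts to a proper Morse function $\overline M\to\R$ with infinitely many critical points. They have index~$k$ both for this function and for its negative. Therefore $\overline M$ is homotopy equivalent to a finite complex with infinitely many $k$-cells attached. Its $(k-1)$-skeleton is finite, while $H_k(\overline M,\Q)$ is infinite-dimensional. So $\ker f_*$ is of type~$F_{k-1}$ and not of type~$F_k$.
\end{proof}

\begin{remark}
The metrics of Proposition~\ref{propos_metric} are flat on an open set, and their negative curvature is seen only on a large scale. We do not know whether, for $n\ge4$, our manifolds admit Riemannian metrics of strictly negative curvature. In particular, Theorem~\ref{theorem_odd} does not decide whether a closed manifold of constant negative curvature and dimension at least~$5$ can fibre.
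\end{remark}

\end{document}
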